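\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\JJ}{\mathcal{J}}

\title[Berman-Gibbs thresholds and basis type divisors]
{On the optimal convergence rate of the Berman-Gibbs thresholds}
\author{Claude}
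\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the log canonical threshold $\gamma_k$ of Berman's determinantal
divisor at level $k$ differs from the delta invariant by at most $C/k$.
This holds for every polarized log terminal pair of dimension at least two,
the constant $C$ depends only on a few numerical data, and the order $1/k$
is optimal. In particular, the K-stability of a Fano variety is equivalent to
its Berman-Gibbs stability, and can be certified at one finite level.
In a bounded family of Fano varieties, a single level decides the K-stability
and the K-semistability of all members.
\end{abstract}

\maketitle

\footnote{2020 \textit{Mathematics Subject Classification}.
Primary 14J45; Secondary 14F18, 32Q20.}
\footnote{\textit{Key words and phrases}.
Fano varieties, K-stability, Berman-Gibbs stability, log canonical thresholds}

\section*{Introduction}

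This paper compares two stability conditions for Fano varieties, both of which
come from the search for K\"ahler-Einstein metrics. The first is the K-stability.
Fujita and Odaka \cite{FO} introduced an invariant $\delta(X)$, built from
anticanonical divisors of basis type, and conjectured that it detects the
K-stability. This is now a theorem, by \cite{FO, BJ, LXZ}.

The second is due to Berman \cite{Ber13}, who proposed to recover the
K\"ahler-Einstein metric from $N_k=h^0(-kK_X)$ random points on $X$.
Their law is a negative power of a determinant, and it exists exactly when
the log canonical threshold $\gamma_k(X)$ of a determinantal divisor on
$X^{N_k}$ is bigger than $1$. Fujita \cite{Fjt} proved that
$\liminf\gamma_k(X)>1$ implies the K-stability, and \cite[Theorem 2.5]{FO}
sharpened this to an inequality $\gamma_k(X)\le\delta_k(X)$ at each level.
The converse is a conjecture of Berman; see \cite[\S 7]{Ber13},
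\cite[Remark 2.7]{FO} and the problem list \cite[\S 2.3]{XZ}.
The difficulty is that the dimension of $X^{N_k}$ goes to infinity, and
most valuations on $X^{N_k}$ do not come from valuations on $X$.

An asymptotic answer would not tell us at which levels the random points
exist, nor what one value of $\gamma_k(X)$ says about $X$.
Our purpose is to compare the two theories at a \emph{finite} level,
with an error term of optimal order.

\subsection*{Notation}

\begin{itemize}

\item The base field $\Bbbk$ is algebraically closed of characteristic zero.

\item $(X,\Delta)$ is a projective klt pair of dimension $n\ge 2$, where
$\Delta$ is an effective $\mathbb{Q}$-divisor, and $L$ is an ample Cartier
divisor. We set $R_k:=H^0(X,kL)$ and $N_k:=\dim R_k$.

\item A divisorial valuation is a positive multiple of $\ord_F$ for a prime
divisor $F$ over the variety in question. Its log discrepancy is written
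$A_{(X,\Delta)}(v)$. For an ideal $\bb$, the multiplier ideal
$\JJ(X,\Delta;\bb^c)$ consists of the functions $\sigma$ with
$v(\sigma)>c\,v(\bb)-A_{(X,\Delta)}(v)$ for every divisorial $v$.
See \cite{KM, Laz}.

\item $\alpha>0$ is the infimum of $\lct(X,\Delta;D)$ over the effective
$\mathbb{Q}$-divisors $D\sim_{\mathbb{Q}}L$. We fix $\alpha_0\in(0,\alpha]$.

\item We fix $\ell\in\mathbb{Z}_{>0}$ such that $mL$ is very ample for all
$m\ge\ell$ and $\ell L-(K_X+\Delta)$ is ample. We set $m_0:=(n+1)\ell$.

\item A \emph{constant} means a positive real number depending only on
$n$, $L^n$, $\ell$ and $\alpha_0$. The letter $C$ denotes a constant,
which may change from line to line.
\end{itemize}

The two thresholds are defined as follows.

\begin{definition}[\cite{FO}]\label{delta.def}
A divisor of \emph{$k$-basis type} is a $\mathbb{Q}$-divisor
$\frac{1}{kN_k}\sum_i\dv(s_i)$, where $s_1,\dots,s_{N_k}$ is a basis of $R_k$.
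Let $\delta_k$ be the infimum of $\lct(X,\Delta;D)$ over these divisors $D$,
and let $\delta:=\limsup_k\delta_k$.
\end{definition}

\begin{definition}[\cite{Ber13}]\label{gamma.def}
Let $\mathcal{D}_k$ be the divisor on $X^{N_k}$ defined by the section
$\det(s_i(x_a))_{i,a}$. Give $X^{N_k}$ the boundary $\Delta_{N_k}$ which is the
sum of the pullbacks of $\Delta$. We set
\[
\gamma_k:=\lct\Bigl(X^{N_k},\Delta_{N_k};\frac1k\mathcal{D}_k\Bigr).
\]
\end{definition}

In \cite{Fjt, FO} the threshold is taken only along the diagonal. That version
lies between $\gamma_k$ and $\delta_k$, so all our results apply to it as well.

\begin{theorem}[Main theorem]\label{main.intro}
There is a constant $C$ such that, for every $k\ge\ell$,
\[
\delta-\frac{C}{k}\le\gamma_k\le\delta_k\le\delta+\frac{C}{k}.
\]
\end{theorem}

The new part is the first inequality. The order $1/k$ cannot be improved in any
dimension, even for toric Fano manifolds (Theorem \ref{sharp}).

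For a $\mathbb{Q}$-Fano variety $X$, we write $\gamma_k(X)$, $\delta_k(X)$ and
$\delta(X)$ for the invariants formed from the spaces $H^0(-kK_X)$ with $-kK_X$
Cartier. We call $X$ \emph{Berman-Gibbs stable} (resp., \emph{semistable}) if
$\liminf_k\gamma_k(X)>1$ (resp., $\ge1$). The first condition is also called
uniform Gibbs stability.

\begin{theorem}[K-stability at a finite level]\label{fano.intro}
\leavevmode
\begin{enumerate}
\item[(i)] For a $\mathbb{Q}$-Fano variety $X$ we have
$\gamma_k(X)=\delta(X)+O(1/k)$. In particular, $X$ is K-stable
$($resp., K-semistable$)$ if and only if it is Berman-Gibbs stable
$($resp., semistable$)$.
\item[(ii)] For each $n$, there are $k\in\mathbb{Z}_{>0}$ and $\varepsilon>0$
such that an $n$-dimensional Fano manifold $X$ is K-stable
$($resp., K-semistable$)$ if and only if $\gamma_k(X)>1+\varepsilon$
$($resp., $\gamma_k(X)>1-\varepsilon)$.
\end{enumerate}
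\end{theorem}

Statement (ii) holds for any bounded family; see Theorem \ref{family}.
We should also say what is not proved here. Our results are algebraic, and we do
not study the convergence of Berman's random points. We do not determine the
coefficient of $1/k$ either. Thus, when $\delta(X)=1$, we do not decide the sign
of $\gamma_k(X)-1$.

Let us explain the idea. A valuation computing $\gamma_k$ gives $N_k$ points of
$X$ over a valued field. Its log discrepancy is a sum of ``conditional'' log
discrepancies, as in the chain rule for entropy. Because the valuation is
extremal, the Lagrange interpolation sections of these points are very singular
at \emph{all} of the points at once. Multiplier ideals carry this singularity
down to any level $m\le k$, with a relative loss of order $1/m$. At level $m$,
the resulting basis is defined by only $N_m$ of the points, so that $\delta_m$
bounds the conditional log discrepancy of every other point. Summing over the
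dyadic levels gives the error $1/k$.

In Section \ref{prep}, we prove a uniform estimate for the sections of
multiplier ideals and deduce the upper bounds in Theorem \ref{main.intro}.
In Section \ref{cond}, we introduce the conditional log discrepancies and prove
the lower bound. The last section treats Fano varieties and the optimality.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Basis type divisors and multiplier ideals}\label{prep}

This section is a preparation. The combination of Okounkov bodies and multiplier
ideals follows Blum and Jonsson \cite{BJ}. Error estimates for $\delta_k$ were
studied by Jin, Rubinstein and Tian \cite{JRT} and by Peng \cite{Pen}, and we
claim no novelty for Theorem \ref{upper}. We give proofs since we need bounds
which are uniform in the linear system.

We begin with a standard lifting lemma (cf.\ \cite[\S 9.5]{Laz}).

\begin{lemma}\label{lift}
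Let $Z$ be a normal integral scheme, projective over a field of characteristic
zero or over a discrete valuation ring essentially of finite type over $\Bbbk$.
Let $Y\subset Z$ be a normal prime Cartier divisor. Let $\Theta\ge0$ be a
$\mathbb{Q}$-divisor not containing $Y$ with $K_Z+\Theta$ $\mathbb{Q}$-Cartier,
and write $(K_Z+\Theta+Y)|_Y=K_Y+\Theta_Y$ by adjunction. Let $\bb$ be an ideal
with $\bb|_Y\ne0$, let $c\in\mathbb{Q}_{\ge0}$, and let $M$ be a Cartier divisor.
Take a log resolution $\pi\colon Z'\to Z$ of these data, with
$\bb\cdot\mathcal{O}_{Z'}=\mathcal{O}_{Z'}(-B)$, and assume that
\[
\pi^*(M-K_Z-\Theta-Y)-cB
\]
is nef and big over the base. Then any section of
$M|_Y\otimes\JJ(Y,\Theta_Y;(\bb|_Y)^c)$ extends to some $\sigma\in H^0(Z,M)$ with
\[
v(\sigma)\ge c\,v(\bb)-A_{(Z,\Theta+Y)}(v)
\]
for every divisorial $v$. The inequality is strict unless $v$ is a multiple of
$\ord_Y$.
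\end{lemma}

\begin{proof}
Write $\pi^*(K_Z+\Theta+Y)+cB=K_{Z'}+Y'+G$, where $Y'$ is the strict transform
of $Y$. The given section is a section of $(\pi^*M-\lfloor G\rfloor)|_{Y'}$.
By the Kawamata-Viehweg vanishing theorem,
$H^1(Z',\pi^*M-\lfloor G\rfloor-Y')=0$. Hence the section extends to $Z'$.
The negative part of $G$ is exceptional, so we get $\sigma\in H^0(Z,M)$ with
$\pi^*\dv(\sigma)\ge\lfloor G\rfloor$. The inequalities follow because
$(Z',Y'+\{G\})$ is plt.
\end{proof}

\begin{lemma}\label{count}
We have $|N_m-L^nm^n/n!|\le Cm^{n-1}$ for $m\ge1$. Moreover, let
$\kappa\supset\Bbbk$ be a field, let $k,m\ge2m_0$, and let
$0\neq U\subset R_k\otimes\kappa$ be a subspace with base ideal $\bb$.
Set $c:=(m-m_0)/k$. Then
\[
W:=H^0\bigl(X_\kappa,mL\otimes\JJ(X_\kappa,\Delta_\kappa;\bb^c)\bigr)
\]
is nonzero, and
\[
\frac{\dim W}{N_m}\ge\frac{\dim U}{N_k}-\frac Cm-\frac Ck.
\]
\end{lemma}

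\begin{proof}
We may assume that $\kappa$ is algebraically closed, and we drop it from the
notation. Set $H:=\ell L$. Take a flag $X=Y_0\supset\cdots\supset Y_n=\{y\}$,
where $Y_i$ for $i<n$ is cut out by $i$ general members of $|H|$, and $y$ is a
general point of the curve $Y_{n-1}$. Let $\nu$ be the valuation of this flag
\cite{LM}, extended to $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisors.

\begin{claim}\label{floor}
Let $0\le D\sim_{\mathbb{Q}}tL$, and let $m$ be an integer such that
$(m-t)L-(K_X+\Delta)-nH$ is ample. Then $mL\otimes\JJ(X,\Delta+D)$ has a section
$\sigma$ with $\nu(\sigma)=\lfloor\nu(D)\rfloor$.
\end{claim}

\begin{proof}[Proof of Claim \ref{floor}]
We use induction on $n\ge1$. If $n=1$, the degree of
$mL-\lfloor\Delta+D\rfloor-K_X$ is at least $2$. Thus
$mL-\lfloor\Delta+D\rfloor$ has a section not vanishing at $y$, which is what we
want since $y$ is not on $\Delta$.

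If $n>1$, write $D=zY_1+D_1$, where $D_1$ does not contain $Y_1$.
Then $D_1\sim_{\mathbb{Q}}t_1L$ with $t_1=t-\ell z$. Set
$m':=m-\ell\lfloor z\rfloor$, so that $m'-t_1\ge m-t$. By induction,
$m'L|_{Y_1}\otimes\JJ(Y_1,(\Delta+D_1)|_{Y_1})$ has a section with valuation
$\lfloor\nu(D_1|_{Y_1})\rfloor$. Extend it to $\sigma_1\in R_{m'}$ by
Lemma \ref{lift}, with $\Theta=\Delta+D_1$ and $c=0$. The inequalities there
show that $\sigma_1$ lies in $\JJ(X,\Delta+D_1+\{z\}Y_1)$. Multiplying
$\sigma_1$ by the $\lfloor z\rfloor$-th power of the equation of $Y_1$, we get
$\sigma$.
\end{proof}

Let $Q\subset\mathbb{R}^n$ be the convex hull of $\nu(U\setminus\{0\})$, which
is a set of $\dim U$ lattice points. It lies in the cube of side
$k\ell^{n-1}L^n$. Adding a unit coordinate segment to a convex set increases its
volume by the volume of its projection. Hence
\begin{equation}\label{lattice}
\dim U\le\vol(Q+[0,1]^n)\le\vol(Q)+Ck^{n-1}.
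\end{equation}
For $s_i\in U\setminus\{0\}$ and rational $\theta_i\ge0$ with $\sum\theta_i=1$,
the divisor $D=c\sum\theta_i\dv(s_i)$ satisfies
$D\sim_{\mathbb{Q}}(m-m_0)L$ and
$\JJ(X,\Delta+D)\subset\JJ(X,\Delta;\bb^c)$. The points $\nu(D)$ are dense in
$cQ$. By Claim \ref{floor}, we have $W\ne0$, and the closed unit cubes based at
the points of $\nu(W\setminus\{0\})$ cover $cQ$. Therefore
\begin{equation}\label{lower.W}
\dim W\ge c^n\vol(Q)\ge(m-m_0)^n\Bigl(\frac{\dim U}{k^n}-\frac Ck\Bigr).
\end{equation}

The Okounkov body of $L$ has volume $L^n/n!$ \cite[Theorem A]{LM}. So
\eqref{lattice}, which is valid for all $k\ge1$, gives
$N_k\le L^nk^n/n!+Ck^{n-1}$. Taking $U=R_k$ and $k\to\infty$ in \eqref{lower.W}
gives $N_m\ge L^n(m-m_0)^n/n!$ for $m\ge2m_0$. This proves the first assertion.
The second follows from it and \eqref{lower.W}.
\end{proof}

\begin{theorem}\label{upper}
We have $\alpha_0\le\delta\le(n+1)\ell$. For $k\ge\ell$, we have
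$|\delta_k-\delta|\le C/k$ and $\gamma_k\le\delta_k$.
\end{theorem}

\begin{proof}
Let $F$ be a prime divisor over $X$, with log discrepancy $A$. Let
$\mathcal{F}^xR_k$ be the subspace of sections with $\ord_F\ge x$, and set
\[
S_k(F):=\int_0^{\infty}\frac{\dim\mathcal{F}^{kx}R_k}{N_k}\,dx.
\]
This is the maximum of $\ord_F(D)$ over the divisors $D$ of $k$-basis type
\cite[Lemma 2.2]{FO}. Thus $1/\delta_k=\sup_FS_k(F)/A$. The integrand vanishes
for $x>A/\alpha_0$.

Let $k,m\ge2m_0$. Lemma \ref{count} for $U=\mathcal{F}^{kx}R_k$ gives
\[
\frac{\dim\mathcal{F}^{(m-m_0)x-A}R_m}{N_m}\ge
\frac{\dim\mathcal{F}^{kx}R_k}{N_k}-\frac Cm-\frac Ck,
\]
which is trivially true also when $U=0$. Integrating over $[0,A/\alpha_0]$, we get
\[
S_k(F)\le\frac{mS_m(F)+A}{m-m_0}+\Bigl(\frac Cm+\frac Ck\Bigr)A
\le S_m(F)+\Bigl(\frac Cm+\frac Ck\Bigr)A.
\]
As $k$ and $m$ can be exchanged, $|1/\delta_k-1/\delta_m|\le C/m+C/k$, and so
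$|1/\delta_k-1/\delta|\le C/k$. Clearly $\delta\ge\alpha_0$. For a general
$F\in|\ell L|$ we have $A=1$ and $S_k(F)\to1/((n+1)\ell)$, whence
$\delta\le(n+1)\ell$. This gives $|\delta_k-\delta|\le C/k$ when $k$ exceeds a
constant. For the other $k$, use $\delta_k\le kN_k$.

The last assertion is \cite[Theorem 2.5]{FO}, and the same proof works for pairs.
Namely, let $F$ be a smooth divisor on a resolution $Y$ of $X$. The blow up of
$F^{N_k}\subset Y^{N_k}$ gives a divisor with log discrepancy $N_kA$, along which
$\frac1k\mathcal{D}_k$ has order at least $N_kS_k(F)$. Note that its center
meets the diagonal.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Via ``conditional'' log discrepancies}\label{cond}

The goal of this section is the following result. Together with
Theorem \ref{upper}, it proves Theorem \ref{main.intro}.

\begin{theorem}[Lower bound of the Berman-Gibbs thresholds]\label{main}
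For every $k\ge\ell$, we have $\gamma_k\ge\delta-C/k$.
\end{theorem}

\subsection{Valuations on self products}

Let $I$ be a finite set and let $w$ be a divisorial valuation on $X^I$.
Products of copies of $X$ always carry the product boundary.
For $S\subset I$, let $\KK_S:=\Bbbk(X^S)$, let $\oo_S$ be the valuation ring of
$w|_{\KK_S}$, and let $\kappa_S$ be its residue field. The valuation
$w|_{\KK_S}$ is divisorial or trivial \cite[Lemma 4.1]{BHJ}. We write $A(S)$ for
its log discrepancy, which is $0$ in the trivial case. For $S=I$ we simply write
$\KK$, $\oo$ and $\kappa$.

The projections define points $x_a\in X(\oo)$ for $a\in I$. For
$s\in R_m\otimes\KK$, the number $w(s(x_a))$ is defined by using a local
generator of $mL$ at the center of $x_a$. We call $s\in R_m\otimes\oo_S$
\emph{primitive} if its image in $R_m\otimes\kappa_S$ is nonzero.

\begin{definition}
For $a\notin S$, the \emph{conditional log discrepancy} is
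\[
A(a\mid S):=A(S\cup\{a\})-A(S).
\]
\end{definition}

For any total order on $I$, we have the chain rule
\begin{equation}\label{chain}
A(I)=\sum_{a\in I}A\bigl(a\mid\{b\in I: b<a\}\bigr).
\end{equation}

\begin{lemma}\label{adj}
Let $a\notin S$, and regard $w|_{\KK_{S\cup\{a\}}}$ as a valuation on $X_{\oo_S}$.
\begin{enumerate}
\item[(i)] $A(a\mid S)$ is its log discrepancy with respect to
$(X_{\oo_S},\Delta_{\oo_S}+X_{\kappa_S})$, where the special fiber
$X_{\kappa_S}$ is omitted if $\oo_S$ is a field. In particular $A(a\mid S)\ge0$.
\item[(ii)] If $\sigma\in R_m\otimes\oo_S$ is primitive, then
$\alpha_0\, w(\sigma(x_a))\le mA(a\mid S)$.
\item[(iii)] If $\sigma_1,\dots,\sigma_{N_m}$ is an $\oo_S$-basis of
$R_m\otimes\oo_S$, then
\[
\frac{\delta_m}{mN_m}\sum_iw(\sigma_i(x_a))\le A(a\mid S).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $w|_{\KK_S}=e\cdot\ord_F$, where $F$ is a divisor on a smooth model
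$Y$ of $X^S$. Near the generic point of $F$, the crepant boundary on $Y$ is
$(1-A(S)/e)F$. On $Y\times X$, raising this coefficient to $1$ lowers the log
discrepancy of our valuation by $A(S)$. This proves the formula in (i), which is
clear if $w|_{\KK_S}$ is trivial. The pair in (i) is log canonical, so
$A(a\mid S)\ge0$.

The log canonical threshold is a constructible function on the space of sections,
and on the space of bases. Hence the lower bounds given by $\alpha_0$ and
$\delta_m$ remain valid over $\kappa_S$. Now (ii) and (iii) follow from (i) and
the inversion of adjunction \cite[Theorem 5.50]{KM} along the special fiber,
applied with slightly smaller coefficients.
\end{proof}

The next lemma thickens the point $x_a$ to a polydisc. The construction is the
canonical base change of a point of a Berkovich space (cf.\ \cite{Poi}), and the
computation with logarithmic forms is in the spirit of \cite{Tem}.

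\begin{lemma}\label{disc}
Let $a\in I$ and $S=I\setminus\{a\}$. There is a divisorial valuation $u_a$ on
$X^I\times X$ extending $w$, with the following properties for all $m$.
\begin{enumerate}
\item[(i)] $u_a(s)\le w(s(x_a))$ for $s\in R_m\otimes\KK$, with equality for
$s\in R_m\otimes\KK_S$.
\item[(ii)] The log discrepancy of $u_a$ with respect to
$(X_\oo,\Delta_\oo+X_\kappa)$ is $A(a\mid S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a uniformizer of $\oo$. We choose $z_1,\dots,z_n\in\KK^\times$ as
follows. If $w|_{\KK_S}$ is nontrivial, they are units lifting a transcendence
basis of $\kappa/\kappa_S$. Otherwise, $z_1=t$ and $z_2,\dots,z_n$ are units
lifting such a basis. In both cases, the forms $\dlog z_i$ and a basis of the
logarithmic differentials of $\oo_S$ together give a basis of the module
$\Omega_{\oo/\Bbbk}+\oo\dlog t$ of logarithmic differentials of $\oo$.
(Here we use characteristic zero. For a field, we take ordinary differentials.)

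This has two consequences. Firstly, the $\KK_S$-derivations
$\theta_i=z_i\partial/\partial z_i$ of $\KK$ belong to the dual basis, so that
$w(\theta_ig)\ge w(g)$ for $g\in\KK$. Secondly, let $\Omega$ be a local generator
of a Cartier multiple $r(K_X+\Delta)$ at the center of $x_a$, and write
\[
x_a^*\Omega=h\cdot(\dlog z_1\wedge\dots\wedge\dlog z_n)^{\otimes r}
\]
as a relative form over $\KK_S$. The log discrepancy of a divisorial valuation is
the order of a local generator of the log canonical sheaf with respect to a
generator of the logarithmic top forms. Applying this on $X^I$ and on $X^S$,
we get
\begin{equation}\label{forms}
A(a\mid S)=w(h)/r.
\end{equation}

Let $\KK'$ be a second copy of $\KK=\KK_S(X)$, and write $g'$ for the copy of
$g\in\KK$. Then $\KK\otimes_{\KK_S}\KK'$ is a domain whose fraction field is the
function field of $X^I\times X$. The Taylor expansion under
$z_i\mapsto z_i(1+T_i)$ defines a homomorphism of $\KK$-algebras
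\[
\KK\otimes_{\KK_S}\KK'\to\oo[[T_1,\dots,T_n]][1/t],\qquad
g'\mapsto\sum_{\beta\in\mathbb{Z}_{\ge0}^n}
\Bigl(\prod_i\binom{\theta_i}{\beta_i}\Bigr)(g)\cdot T^\beta.
\]
It is injective, since its image has transcendence degree $n$ over $\KK$.
Define $u_a$ as the minimum of $w$ on the coefficients of the expansion.
This is a valuation extending $w$. The expansion of $g'$ has constant term $g$,
and all its coefficients have value at least $w(g)$. Hence $u_a(g')=w(g)$.
Since taking the constant term is the evaluation at $x_a$, we get (i).

The units $z_i'/z_i$ have residues $1+T_i$, which are algebraically independent
over $\kappa$. Thus $u_a$ is divisorial, and these units can be used in
\eqref{forms} for $u_a$ over $\KK$. Relative to $\KK$ we have
$\dlog(z_i'/z_i)=\dlog z_i'$. So the conditional log discrepancy of the new
factor is $u_a(h')/r=w(h)/r$. By Lemma \ref{adj} (i), this is (ii).
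\end{proof}

We also need some linear algebra. Given real numbers $q_a$ for $a\in S$, define
the \emph{weight} of $\sigma\in R_m\otimes\KK$ by
\[
\wt(\sigma):=\min_{a\in S}\bigl(w(\sigma(x_a))-q_a\bigr)
\in\mathbb{R}\cup\{\infty\}.
\]

\begin{lemma}\label{gauss}
There are a subset $J\subset S$ with $|J|\le N_m$ and an $\oo_J$-basis
$\sigma_1,\dots,\sigma_{N_m}$ of $R_m\otimes\oo_J$ such that
\begin{equation}\label{orth}
\wt\Bigl(\sum_ic_i\sigma_i\Bigr)=\min_i\bigl(w(c_i)+\wt(\sigma_i)\bigr)
\qquad(c_i\in\KK).
\end{equation}
For $\lambda\in\mathbb{R}$, the image of
$\{\sigma\in R_m\otimes\oo:\wt(\sigma)\ge\lambda\}$ in $R_m\otimes\kappa$ has
dimension $\#\{i:\wt(\sigma_i)\ge\lambda\}$. If $|S|=N_m$, then
\[
w\bigl(\det(\sigma_i(x_a))\bigr)=\sum_i\wt(\sigma_i)+\sum_{a\in S}q_a.
\]
\end{lemma}

\begin{proof}
This is the Gaussian elimination. Start with a basis of $R_m$. Among the pairs
of a basis element $\sigma$ and $a\in S$, choose $(\sigma_1,a_1)$ minimizing
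$w(\sigma(x_a))-q_a$. Replace each other basis element $\sigma$ by
\[
\sigma-\frac{\sigma(x_{a_1})}{\sigma_1(x_{a_1})}\,\sigma_1.
\]
The coefficient lies in $\oo_{\{a_1\}}$. Repeat this with the remaining basis
elements, as long as one of them has finite weight. Let $J=\{a_1,a_2,\dots\}$.
We obtain an $\oo_J$-basis in which each finite $\wt(\sigma_i)$ is attained at
$a_i$, and $\sigma_{j}(x_{a_i})=0$ for $j>i$.

The inequality $\ge$ in \eqref{orth} is clear. For the equality, evaluate at
$x_{a_i}$, where $i$ is the smallest index attaining the minimum on the right
hand side. The second assertion follows from \eqref{orth}. If $|S|=N_m$, the
determinant is nonzero as the $x_a$ are independent generic points. The last
assertion then follows from the triangular form of the matrix.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $k$ is bigger than any given constant. By Theorem \ref{upper},
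there is a constant $\Gamma\ge\alpha_0$ with $\gamma_k\le\Gamma$ for all
$k\ge\ell$. Set $N:=N_k$ and $I:=\{1,\dots,N\}$. Take a divisorial valuation $w$
on $X^I$ computing $\gamma_k$. With $A:=A(I)$ and $f:=w(\mathcal{D}_k)$, we have
\[
kA=\gamma_kf,\qquad f>0.
\]

For $a\in I$, let $g_a\in R_k\otimes\oo_{I\setminus\{a\}}$ be a primitive section
vanishing at $x_b$ for all $b\ne a$. It is unique up to a unit, and
$g_a(x_a)\ne0$. We set
\[
p_a:=w(g_a(x_a))\ge0,\qquad P:=\max_ap_a,\qquad
b_a:=A(a\mid I\setminus\{a\}).
\]
The following is the only place where we use the extremality of $w$.

\begin{claim}\label{extremal}
We have $kb_a\le\Gamma p_a$ for every $a\in I$.
\end{claim}

\begin{proof}[Proof of Claim \ref{extremal}]
Let $S=I\setminus\{a\}$. Expanding along the column of $x_a$, we write the
determinant as $e\cdot g_a(x_a)$ with $e\in\oo_S$. Thus $w(e)=f-p_a$.
Extend $w|_{\KK_S}$ to $X^I$ by the order along the special fiber of $X_{\oo_S}$.
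This valuation has log discrepancy $A(S)$ by Lemma \ref{adj} (i). Its value on
$\mathcal{D}_k$ is $w(e)$, because $g_a$ is primitive. By the definition of
$\gamma_k$,
\[
kA(S)\ge\gamma_k(f-p_a).
\]
(Both sides vanish if $w|_{\KK_S}$ is trivial.) Subtracting this from
$kA=\gamma_kf$, we get $kb_a\le\gamma_kp_a$.
\end{proof}

On $R_k\otimes\KK$, we use the weight
$\wt(s):=\min_{a\in I}(w(s(x_a))-p_a)$, and we set
\[
M^\lambda:=\{s\in R_k\otimes\oo:\wt(s)\ge\lambda\}.
\]
The Lagrange interpolation formula reads
\begin{equation}\label{lagrange}
s=\sum_{a\in I}e_ag_a,\qquad e_a:=\frac{s(x_a)}{g_a(x_a)},\qquad
w(e_a)=w(s(x_a))-p_a.
\end{equation}
Hence a primitive section has weight in $[-P,0]$. Also $\wt(g_a)=0$.
Let $\lambda_1,\dots,\lambda_N\in[-P,0]$ be the weights of the basis given by
Lemma \ref{gauss}, and let $\bar\lambda$ be their mean. Then
\begin{equation}\label{total}
f=\sum_{a\in I}(\bar\lambda+p_a),\qquad|\bar\lambda+p_a|\le P.
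\end{equation}
In particular $P>0$.

The point of this choice of weight is that any one of the points can be left out.

\begin{claim}\label{all.points}
For $\lambda\le0$, $s\in M^\lambda$ and $a\in I$, we have
$u_a(s)\ge\lambda+p_a$.
\end{claim}

\begin{proof}[Proof of Claim \ref{all.points}]
Let $S=I\setminus\{a\}$, and let $\wt_S$ be the weight in which the minimum is
taken only over $S$. Apply \eqref{lagrange} to $\sigma\in R_k\otimes\oo$. Since
$e_ag_a=\sigma-\sum_{b\ne a}e_bg_b$ and $g_a$ is primitive, we have
\[
w(\sigma(x_a))-p_a\ge\min\{0,\wt_S(\sigma)\}.
\]
Let $\sigma_i$ be the basis of Lemma \ref{gauss} for $\wt_S$. It is defined over
$\oo_S$. So Lemma \ref{disc} (i) gives
$u_a(\sigma_i)\ge p_a+\min\{0,\wt_S(\sigma_i)\}$. Write $s=\sum c_i\sigma_i$.
Then $w(c_i)\ge0\ge\lambda$, and $w(c_i)+\wt_S(\sigma_i)\ge\lambda$ by
\eqref{orth}. Thus $u_a(c_i\sigma_i)\ge\lambda+p_a$ for every $i$.
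\end{proof}

Now we pass to a lower level $m$ with $2m_0\le m\le k$. Set $c:=(m-m_0)/k$.
Apply Lemma \ref{gauss} to $R_m$, with $S=I$ and $q_a:=cp_a-b_a$. We obtain a set
$J_m\subset I$ with $|J_m|\le N_m$ and an $\oo_{J_m}$-basis
$\sigma_1,\dots,\sigma_{N_m}$. Let $\mu_1,\dots,\mu_{N_m}$ be its weights.
By definition,
\begin{equation}\label{level.m}
w(\sigma_i(x_a))\ge\mu_i+cp_a-b_a\quad(a\in I),\qquad\mu_i\ge-cP.
\end{equation}

\begin{claim}\label{descend}
We have $\max_i\mu_i\ge0$ and
\[
\frac1{N_m}\sum_i\min\{\mu_i,0\}\ge c\bar\lambda-\frac{CP}{k}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{descend}]
Let $\lambda\le0$. Let $\bb$ be the base ideal of $M^\lambda$ on $X_\oo$, and let
$U$ be the image of $M^\lambda$ in $R_k\otimes\kappa$. Then
$\dim U=\#\{i:\lambda_i\ge\lambda\}$, and $U\ne0$ since $g_a\in M^0$.
The sheaf $kL\otimes\bb$ is globally generated and $m_0L-(K_X+\Delta)$ is ample.
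Hence Lemma \ref{lift} applies to $Z=X_\oo$, $Y=X_\kappa$ and $M=mL$.
So every element of the space $W$ of Lemma \ref{count} lifts to some
$\sigma\in R_m\otimes\oo$ such that, for all $a\in I$,
\[
w(\sigma(x_a))\ge u_a(\sigma)\ge c\,u_a(\bb)-b_a\ge c\lambda+q_a.
\]
Here we used Lemma \ref{disc} and Claim \ref{all.points}. By Lemma \ref{gauss},
we get $\#\{i:\mu_i\ge c\lambda\}\ge\dim W$. For $\lambda=0$, this gives the
first assertion. In general, Lemma \ref{count} gives
\[
\frac{\#\{i:\mu_i\ge c\lambda\}}{N_m}\ge
\frac{\#\{i:\lambda_i\ge\lambda\}}{N}-\frac Cm.
\]
Integrate this over $\lambda\in[-P,0]$. As $\mu_i\ge-cP$ and $\lambda_i\ge-P$,
the mean of $\min\{\mu_i,0\}$ is at least $c\bar\lambda-CcP/m$. Finally, note
that $c\le m/k$.
\end{proof}

Next we show that no $p_a$ is much larger than expected.

\begin{claim}\label{uniform}
We have $NP\le CkA$.
\end{claim}

\begin{proof}[Proof of Claim \ref{uniform}]
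We first compare $P$ with the mean of the $p_a$. Choose $a$ with $p_a=P$, and set
$j:=\lfloor\alpha_0k/(3\Gamma)\rfloor\le k/3$. As $k$ is large, we have
$N_j\ge N/C$, and there is $s_0\in R_{k-j}$ not vanishing at the center of $x_a$.
Let $g\in R_j\otimes\oo$ be primitive. Then $s_0g$ is primitive, and
\[
\wt(s_0g)+P\le u_a(s_0g)=u_a(g)\le\frac{jb_a}{\alpha_0}\le\frac P3.
\]
The first inequality is Claim \ref{all.points}, the second is
Lemma \ref{adj} (ii) for the valuation $u_a$, and the last is
Claim \ref{extremal}. On the other hand, by \eqref{orth}, a primitive section in
the span of the basis elements with $\lambda_i\ge-P/2$ has weight at least
$-P/2$. So this span meets $s_0\cdot(R_j\otimes\KK)$ trivially, and at least
$N_j$ of the $\lambda_i$ are smaller than $-P/2$. By \eqref{total}, we have
$0<f\le\sum_ap_a-N_jP/2$. Therefore
\begin{equation}\label{max.mean}
NP\le C\sum_{a\in I}p_a.
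\end{equation}

Now let $m$ be the constant $2m_0+\lceil\Gamma\rceil$. By Claim \ref{extremal},
we have $cp_a-b_a\ge p_a/k$ for all $a$. By Claim \ref{descend} and
\eqref{level.m}, there is a primitive $\sigma\in R_m\otimes\oo_{J_m}$ with
$w(\sigma(x_a))\ge p_a/k$ for all $a$. Order $I$ so that $J_m$ comes first.
Then \eqref{chain} and Lemma \ref{adj} (i), (ii) give
\[
\sum_{a\notin J_m}p_a\le\frac{mkA}{\alpha_0}.
\]
Combined with \eqref{max.mean}, this yields $NP\le CkA+CN_mP$. Since $m$ is a
constant and $k$ is large, the last term is at most $NP/2$.
\end{proof}

We can now finish the proof. Let $2m_0\le m\le k$, let $S\supset J_m$ and let
$a\notin S$. By Lemma \ref{adj} (iii), \eqref{level.m} and Claim \ref{descend},
\[
A(a\mid S)\ge\frac{\delta_m}{m}
\Bigl(c(\bar\lambda+p_a)-b_a-\frac{CP}{k}\Bigr).
\]
We have $c=m/k-m_0/k$, $|\bar\lambda+p_a|\le P$, $b_a\le\Gamma P/k$ and
$|\delta_m-\delta|\le C/m$. Hence
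\begin{equation}\label{one.point}
A(a\mid S)\ge\delta\cdot\frac{\bar\lambda+p_a}{k}-\frac{CP}{km}.
\end{equation}

Let $d$ be the largest integer with $2^dm_0\le k$. Set
\[
I_i:=J_{2m_0}\cup J_{4m_0}\cup\dots\cup J_{2^im_0}\quad(1\le i\le d),
\qquad I_{d+1}:=I.
\]
By Lemma \ref{count}, we have $|I_i|\le C2^{in}$ for $1\le i\le d+1$. Order $I$
so that each $I_i$ is an initial segment. In the chain rule \eqref{chain}, we
bound the term of $a\in I_{i+1}\setminus I_i$ by \eqref{one.point} with
$m=2^im_0$. The term of $a\in I_1$ is nonnegative, hence at least
$\delta(\bar\lambda+p_a)/k-CP/k$. Summing up and using \eqref{total}, we get
\begin{equation}\label{dyadic}
A\ge\frac{\delta f}{k}-\frac{CP}{k}\sum_{i=0}^{d}2^{i(n-1)}.
\end{equation}
Since $n\ge2$, the sum is at most $Ck^{n-1}\le CN/k$. By Claim \ref{uniform}, the
error term in \eqref{dyadic} is at most $CA/k$. Consequently
\[
\gamma_k=\frac{kA}{f}\ge\frac{\delta}{1+C/k},
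\]
and the theorem follows as $\delta\le(n+1)\ell$.
\end{proof}

\begin{remark}
The assumption $n\ge2$ is essential only for the sum in \eqref{dyadic}.
For curves, the same proof gives the error term $C(1+\log k)/k$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Relation with the K-stability}

Let us recall how $\delta(X)$ characterizes the K-stability.

\begin{theorem}[\cite{FO, BJ, LXZ}]\label{criterion}
A $\mathbb{Q}$-Fano variety $X$ is K-stable $($resp., K-semistable$)$ if and only
if $\delta(X)>1$ $($resp., $\delta(X)\ge1)$.
\end{theorem}

Let $-qK_X$ be Cartier, and apply Theorem \ref{main.intro} to $\Delta=0$ and
$L=-qK_X$. Since $\gamma_{qk}(X)=q\gamma_k$ and $\delta(X)=q\delta$, we get
\begin{equation}\label{fano.rate}
|\gamma_k(X)-\delta(X)|\le\frac{C_X}{k}
\qquad(k\in q\mathbb{Z},\ k\ge q\ell),
\end{equation}
where $C_X:=q^2C$. With Theorem \ref{criterion}, this proves
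Theorem \ref{fano.intro} (i) and the following effective form of it.

\begin{corollary}\label{effective}
Let $X$ be a $\mathbb{Q}$-Fano variety, and let $k$ be as in \eqref{fano.rate}.
\begin{enumerate}
\item[(i)] If $X$ is K-stable and $k>C_X/(\delta(X)-1)$, then
$(X^{N_k},\frac1k\mathcal{D}_k)$ is klt. Over $\mathbb{C}$, this means that
Berman's probability measure on $X^{N_k}$ exists.
\item[(ii)] If $\gamma_k(X)>1+C_X/k$ for one $k$, then $X$ is K-stable.
If $\gamma_k(X)<1-C_X/k$ for one $k$, then $X$ is not K-semistable.
\end{enumerate}
\end{corollary}

Since the constant depends only on numerical data, the level can be chosen
uniformly. We call a set of $\mathbb{Q}$-Fano varieties \emph{bounded} if its
members are fibers of finitely many $\mathbb{Q}$-Gorenstein families of
$\mathbb{Q}$-Fano varieties over normal varieties. The Fano manifolds of
dimension $n$ form such a set \cite{KMM}, so the next result implies
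Theorem \ref{fano.intro} (ii). Another example is the set of $n$-dimensional
K-semistable $\mathbb{Q}$-Fano varieties with volume at least a given positive
number \cite{Jia}.

\begin{theorem}\label{family}
For a bounded set of $\mathbb{Q}$-Fano varieties, there are
$k\in\mathbb{Z}_{>0}$ and $\varepsilon>0$ such that a member $X$ is K-stable
$($resp., K-semistable$)$ if and only if $\gamma_k(X)>1+\varepsilon$
$($resp., $\gamma_k(X)>1-\varepsilon)$.
\end{theorem}

\begin{proof}
On the base of each family, the alpha and delta invariants of the fibers are
Zariski lower semicontinuous \cite{BL}, and $\min\{\delta,1\}$ is constructible
\cite{BLX}. By noetherianity, the descending chains of closed sets
$\{\alpha\le1/i\}$ and $\{\delta\le1+1/i\}$ become stationary. Hence the alpha
invariants have a positive lower bound, and there is $\varepsilon>0$ such that
every member has $\delta(X)=1$ or $|\delta(X)-1|\ge2\varepsilon$. The numbers $q$
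and $\ell$ can be chosen uniformly, and there are only finitely many volumes.
So \eqref{fano.rate} holds with a common constant $C_X$. Take $k$ as in
\eqref{fano.rate} with $C_X/k<\varepsilon$, and apply Theorem \ref{criterion}.
\end{proof}

Finally, we check that the order of the error term is optimal.

\begin{theorem}\label{sharp}Let $X=\mathbb{F}_1\times\mathbb{P}^{n-2}$, where $\mathbb{F}_1$ is the blow up
of $\mathbb{P}^2$ at a point. Then, for all $k\ge1$,
\[
\delta(X)-\gamma_k(X)\ge\frac{3}{7(7k+4)}.
\]
\end{theorem}

\begin{proof}
The formula for toric varieties in \cite[\S 7]{BJ} gives $\delta(X)=6/7$.
Let $E\subset\mathbb{F}_1$ be the exceptional curve and let
$F:=E\times\mathbb{P}^{n-2}$. The space $H^0(-kK_{\mathbb{F}_1})$ is the sum of
the spaces of binary forms of degree $j$ for $k\le j\le3k$, and $\ord_E=j-k$ on
the $j$-th summand. Therefore
\[
S_k(F)=\frac{\sum_{j=k}^{3k}(j-k)(j+1)}{k\sum_{j=k}^{3k}(j+1)}
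=\frac{7k+4}{6k+3}.
\]
As $F$ has log discrepancy $1$, we conclude that
\[
\gamma_k(X)\le\delta_k(X)\le\frac{6k+3}{7k+4}=\frac67-\frac{3}{7(7k+4)}.
\qedhere
\]
\end{proof}

\end{document}
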